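\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Rational Approximation on Spheres of Large Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kleinbock and Merrill proved a Dirichlet theorem for the approximation of points of the unit sphere $S^n$ by rational points lying on the sphere. The known bounds for its constant grow faster than exponentially with $n$. We show that in the Euclidean norm the best constant has order exactly $\sqrt n$, as does the Hurwitz constant of the sphere. The upper bound comes from a version of Hermite's inequality for null vectors: a unimodular Lorentzian lattice of rank $d$ has a null vector of length $O(\sqrt d)$ with respect to each of its majorants. Along the way, we show that a positive definite unimodular lattice of large rank $d$ represents every even integer beyond a constant multiple of $d$.
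\end{abstract}

\maketitle

\section{Introduction}

Three subjects meet in this paper. The oldest is the representation of large integers by a positive definite quadratic form, where one asks how large is large enough \cite{HI,BrD}. The second began with Cassels' bound for the least zero of an indefinite form \cite{Ca}, and was developed by Birch and Davenport, Schlickewei and many others \cite{BD,Sc,GR}. The most recent is intrinsic Diophantine approximation, in which the points of a sphere or another quadric are approximated by rational points of the same quadric \cite{KM,FKMS}. Our concern is with how the answers depend on the number of variables.

Let $S^n\subset\RR^{n+1}$ be the unit sphere for the Euclidean norm $\|\cdot\|$. Its rational points are written $p/q$, with $p\in\ZZ^{n+1}$ and $q$ a positive integer. Kleinbock and Merrill \cite{KM} showed that there is a constant $D_n$ such that, for every $\alpha\in S^n$ and every $N\ge1$, some $p/q\in S^n$ satisfies
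\begin{equation}\label{eq:dirichlet}
q\le N,\qquad \Big\|\alpha-\frac pq\Big\|\le\frac{D_n}{\sqrt{qN}}.
\end{equation}
(They use the supremum norm, which affects only the constant.) We take $D_n$ as small as possible and call it the \emph{Dirichlet constant} of the sphere. The \emph{Hurwitz constant} is
\[
K_n=\sup_{\alpha\in S^n\setminus\QQ^{n+1}}\ \liminf_{\substack{p/q\in S^n\\ q\to\infty}}\ q\,\Big\|\alpha-\frac pq\Big\|,
\]
and letting $N\to\infty$ in \eqref{eq:dirichlet} gives $K_n\le D_n$. We determine the order of growth of both. There is an absolute constant $C$ such that
\begin{equation}\label{eq:main}
10^{-5}\sqrt n\ \le\ K_n\ \le\ D_n\ \le\ C\sqrt n\qquad\text{for all } n\ge1
\end{equation}
(Theorems \ref{thm:upper} and \ref{thm:lower}).

For the circle and the two-dimensional sphere the Hurwitz constant is known exactly, together with the beginning of the Lagrange spectrum; see \cite{Ko,CK}. For general $n$, the argument of \cite{KM} uses reduction theory and does not supply a value for $D_n$. Explicit constants were found by Moshchevitin \cite{Mo} and improved by Gaudron \cite{Ga}, in both cases for general rational ellipsoids. For the sphere they have the shape $n^{n/2}e^{O(n)}$, and to our knowledge no better rate has been available.

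The same factor appears in the theory of small zeros, for the same reason. Rational points of $S^n$ are the null lines of the Lorentz form
\[
x_1^2+\dots+x_{n+1}^2-t^2,
\]
and \eqref{eq:dirichlet} asks for an integral null vector which is short in a certain Euclidean norm of determinant one. Hermite's inequality provides a lattice vector of length $O(\sqrt n)$, but gives no reason for it to be null. The method of Cassels, Birch and Davenport provides a null vector, at the price of raising Hermite's constant to a power near $n/2$. Theorem \ref{thm:null} says that in a unimodular Lorentzian lattice, asking for a null vector costs only a constant factor.

Here is the idea of the proof. Suppose that the lattice, of rank $d$, has no short null vector. The form then takes few values, none of them zero, on differences of nearby lattice points. A polynomial argument bounds the number of short vectors, and Poisson summation shows that the covering radius is $O(\sqrt d)$. This lets us choose a well placed lattice vector $a$ of negative norm $-m$, with $m$ of order $d$. Its orthogonal complement is positive definite. If the complement contains a vector $b$ of norm exactly $j^2m$ for some bounded $j$, then $ja\pm b$ are the null vectors we want.

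This is where the first subject enters. We need a definite lattice of rank $d$ and small determinant to represent integers as small as a constant times $d$. The general effective results of \cite{HI,BrD} do not reach this range, nor do the coefficient bounds of \cite{JR} for modular forms of level one. The usual asymptotic formula cannot be expected there, since already for $\ZZ^d$ the number of lattice points in such a ball differs from its volume by an exponential factor \cite{MO}. We show that the terms responsible are all \emph{positive}, being values of a Bessel function before its first zero, so that they may be discarded in a lower bound. The result is Theorem \ref{thm:rep}.

We have not tried to optimize any absolute constant, and we do not know whether $K_n/\sqrt n$ has a limit.

Section \ref{sec:back} sets up the dictionary between rational points and null vectors and recalls some facts on theta series. Section \ref{sec:adm} studies lattices without short null vectors. Section \ref{sec:rep} proves the representation theorem, and Section \ref{sec:null} uses it to produce short null vectors. In Section \ref{sec:sphere} we return to the sphere, prove \eqref{eq:main}, and restate it in terms of horoballs.

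\section{Rational points and Lorentzian lattices}\label{sec:back}

\subsection{Lattices and majorants}

Let $V$ be a real vector space of dimension $d$ with a nondegenerate symmetric bilinear form $\ip{\cdot}{\cdot}$, and put $Q(v)=\ip vv$. Two cases will occur, and in each we equip $V$ with a Euclidean norm $|\cdot|$.

In the \emph{definite} case, $Q$ is positive definite and $|v|^2=Q(v)$. In the \emph{Lorentzian} case, $Q$ has signature $(d-1,1)$ with $d\ge3$, and we are given a vector $\tau$ with $Q(\tau)=-1$. We write $v=v_++v_-$ with $v_+\in\tau^\perp$ and $v_-\in\RR\tau$. The \emph{majorant} attached to $\tau$ is
\[
|v|^2=Q(v)+2\ip v\tau^2 .
\]
Thus $|v_-|=|\ip v\tau|$, and
\[
|v|^2=|v_+|^2+|v_-|^2,\qquad Q(v)=|v_+|^2-|v_-|^2.
\]
In both cases $|\ip vw|\le|v||w|$. A \emph{null vector} is a nonzero vector $z$ with $Q(z)=0$. It satisfies $|z|^2=2\ip z\tau^2$.

The dual of a lattice $L\subset V$ is $L^*=\{w\in V:\ip wL\subset\ZZ\}$. The lattice is \emph{integral} if $L\subset L^*$, and its \emph{determinant} is then $\Delta=[L^*:L]$. Its covolume for the Euclidean structure $|\cdot|$ is $\Delta^{1/2}$. It is \emph{unimodular} if $\Delta=1$, and \emph{even} if $Q(L)\subset2\ZZ$.

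\subsection{Rational points as null vectors}

Take $V=\RR^{n+1}\times\RR$ with $Q(x,t)=\|x\|^2-t^2$, and the unimodular lattice $L=\ZZ^{n+2}$. A rational point $p/q\in S^n$ gives a null vector $z=(p,q)\in L$, and up to sign every null vector of $L$ arises in this way. For two such vectors,
\begin{equation}\label{eq:pair}
Q(z-z')=2(qq'-p\cdot p')=qq'\,\Big\|\frac pq-\frac{p'}{q'}\Big\|^2 .
\end{equation}
For $\alpha\in S^n$ and $t\ge0$, put $\tau_t=(\alpha\sinh t,\cosh t)$. These vectors trace out the geodesic ray towards $\alpha$ in the hyperboloid model of hyperbolic space $H^{n+1}$. Since $q-p\cdot\alpha=\frac q2\|\alpha-p/q\|^2$, we have
\begin{equation}\label{eq:height}
|\ip z{\tau_t}|=qe^{-t}+\frac q2\,\Big\|\alpha-\frac pq\Big\|^2\sinh t .
\end{equation}
So a null vector which is short for the majorant of $\tau_t$ is a good approximation to $\alpha$ with controlled denominator.

\subsection{Theta series}

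For a lattice $L\subset V$ and $y>0$, let
\[
\theta_L(y)=\sum_{v\in L}e^{-\pi y|v|^2},
\]
a decreasing function of $y$. Poisson summation gives, for $\xi\in V$,
\begin{equation}\label{eq:poisson}
\sum_{v\in L}e^{-\pi y|v-\xi|^2}=\frac{y^{-d/2}}{\covol L}\sum_{w\in L^*}e^{-\pi|w|^2/y}e^{2\pi i\ip w\xi}.
\end{equation}
(In the Lorentzian case, $L^*$ differs from the Euclidean dual by the isometry $v_++v_-\mapsto v_+-v_-$.) Two standard consequences are
\begin{equation}\label{eq:mono}
\sum_{v\in L}e^{-\pi y|v-\xi|^2}\le\theta_L(y),
\qquad
\theta_L(y)\le\Big(\frac{y'}{y}\Big)^{d/2}\theta_L(y')\quad(y\le y').
\end{equation}
If $L$ is integral of determinant $\Delta$, applying the first of these to each coset of $L$ in $L^*$ gives
\begin{equation}\label{eq:dual}
\theta_{L^*}(y)\le\Delta\,\theta_L(y).
\end{equation}
All implied constants below are absolute.

\section{Lattices without short null vectors}\label{sec:adm}

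In this section we show that an integral lattice with no short null vector has few short vectors of any kind, and that in the unimodular Lorentzian case it has no large holes.

\begin{defn}
An integral lattice $L\subset V$ is \emph{admissible} if it contains no null vector $z$ with $|z|^2\le4d$.
\end{defn}

In the definite case every integral lattice is admissible.

\subsection{Counting short vectors}

The first lemma is the polynomial argument for sets with few distances \cite{LRS}, which is insensitive to the signature. Regev and Stephens-Davidowitz \cite{RS} used this kind of argument to count short vectors in definite integral lattices.

\begin{lemma}\label{lem:few}
Let $X\subset V$, and suppose that the numbers $Q(v-w)$, for distinct $v,w\in X$, lie in a set $E$ of $k$ nonzero real numbers. Then $\#X\le\binom{d+1+k}{k}$.
\end{lemma}

\begin{proof}
For $w\in X$, put $F_w(x)=\prod_{c\in E}(Q(x-w)-c)$. This function is nonzero at $w$ and vanishes on the rest of $X$, so the $F_w$ are linearly independent. As $Q(x-w)=Q(x)-2\ip xw+Q(w)$, each $F_w$ is a polynomial of degree at most $k$ in the $d+1$ functions $x_1,\dots,x_d,Q(x)$. Such polynomials span a space of dimension at most $\binom{d+1+k}{k}$.
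\end{proof}

Combining this with Banaszczyk's estimate for Gaussian tails \cite{Ba} gives bounds for the theta series.

\begin{lemma}\label{lem:theta}
There is an absolute constant $Y\ge1$ such that every admissible lattice $L$ of rank $d$ satisfies
\[
\theta_L(1)\le2^{11d},\qquad \theta_L(Y)\le2e^{d/1000}.
\]
\end{lemma}

\begin{proof}
Let $y\ge1$ and $X=\{v\in L:|v|^2\le d/y\}$. By \eqref{eq:mono},
\[
\sum_{v\in L\setminus X}e^{-\pi y|v|^2}\le e^{-\pi d/2}\theta_L(y/2)\le(2e^{-\pi})^{d/2}\theta_L(y)\le\tfrac12\theta_L(y),
\]
so $\theta_L(y)\le2\,\#X$. For distinct $v,w\in X$ we have $|v-w|^2\le4d/y\le4d$. By admissibility, $Q(v-w)$ is a nonzero integer, and its absolute value is at most $4d/y$. Lemma \ref{lem:few} therefore gives
\[
\theta_L(y)\le2\binom{d+1+k}{k}\qquad\text{for some } k\le 8d/y.
\]
For $y=1$ this is at most $2^{9d+2}\le2^{11d}$.

The binomial coefficient is the coefficient of $u^k$ in $(1-u)^{-(d+2)}$. Hence for $0<u<1$ it is at most $\big((1-u)^{-3}u^{-8/y}\big)^d$. Choose $u$ so that $(1-u)^{-3}\le e^{1/2000}$, and then $Y\ge1$ so that $u^{-8/Y}\le e^{1/2000}$.
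\end{proof}

The constant $Y$ is fixed for the rest of the paper.

\subsection{The covering radius}

Delsarte bounded the covering radius of a code by using a test function which vanishes at the nonzero weights of the dual code \cite{De}. We do something similar, with a test function which vanishes wherever $Q$ is a nonzero integer.

\begin{prop}\label{prop:cover}
Let $L$ be an admissible unimodular Lorentzian lattice of rank $d$. For every $\xi\in V$ there is a vector $a\in L$ with $|a-\xi|\le5\sqrt d$.
\end{prop}

\begin{proof}
For $x\in[-1,1]$, let
\[
g_x(v)=e^{-2\pi|v|^2+\pi ixQ(v)}=\exp\big(-\pi(2-ix)|v_+|^2-\pi(2+ix)|v_-|^2\big).
\]
Its Fourier transform with respect to $\ip{\cdot}{\cdot}$ is
\[
\widehat g_x(u)=(2-ix)^{-(d-1)/2}(2+ix)^{-1/2}\exp\Big(-\frac{\pi|u_+|^2}{2-ix}-\frac{\pi|u_-|^2}{2+ix}\Big).
\]
The real part of $1/(2\pm ix)$ is at least $1/4$, so $|\widehat g_x(u)|\le2^{-d/2}e^{-\pi|u|^2/4}$. Since $L=L^*$, Poisson summation reads
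\[
\sum_{v\in L}g_x(v)e^{2\pi i\ip v\xi}=\sum_{u\in L}\widehat g_x(u-\xi).
\]
Averaging over $x\in[-1,1]$ removes every term on the left with $Q(v)\ne0$, and leaves
\begin{equation}\label{eq:cover}
\Big|\sum_{\substack{v\in L\\ Q(v)=0}}e^{-2\pi|v|^2}e^{2\pi i\ip v\xi}\Big|\le2^{-d/2}\sum_{u\in L}e^{-\pi|u-\xi|^2/4}.
\end{equation}

The term $v=0$ contributes $1$ to the sum on the left. All other terms have $|v|^2>4d$, so by Lemma \ref{lem:theta} they contribute at most $e^{-4\pi d}\theta_L(1)\le(2^{11}e^{-4\pi})^d\le\frac12$ in absolute value. Thus the left side of \eqref{eq:cover} is at least $\frac12$.

Let $\delta$ be the distance from $\xi$ to $L$. By \eqref{eq:mono}, the right side is at most
\[
2^{-d/2}e^{-\pi\delta^2/8}\,\theta_L(1/8)\le2^{-d/2}8^{d/2}2^{11d}e^{-\pi\delta^2/8}=2^{12d}e^{-\pi\delta^2/8}.
\]
Hence $\pi\delta^2/8\le13d\log2$, which gives $\delta^2\le25d$.
\end{proof}

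\section{Integers represented by a definite lattice}\label{sec:rep}

We now turn to the definite case. The goal of this section is the following theorem.

\begin{theorem}\label{thm:rep}
There are absolute constants $A$ and $d_0$ with the following property. Let $\Lambda$ be a positive definite integral lattice of rank $d\ge d_0$ and determinant at most $e^{d/200}$. Then every even integer $M\ge Ad$ equals $Q(b)$ for some $b\in\Lambda$.
\end{theorem}

The threshold has the right order. By the theorem of Conway and Thompson \cite[Chapter II, \S9]{MH}, there are unimodular lattices of rank $d$ whose least nonzero norm is at least $(1+o(1))\,d/(2\pi e)$.

Passing to the sublattice of vectors of even norm, which has index at most two, we may assume that $\Lambda$ is even, with determinant
\begin{equation}\label{eq:det}
\Delta\le4e^{d/200}.
\end{equation}
We take $A=2^{241}Y$, assume that $d$ is large, and set
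\[
y=\frac{d}{2\pi M}\le\frac{2^{-241}}{Y},\qquad B=y^{1-d/2}e^{d/2}.
\]
Note that $e^{\pi My}=e^{d/2}$. For $\operatorname{Re}s>0$, let $\Theta(s)=\sum_{v\in\Lambda}e^{-\pi s|v|^2}$. As $\Lambda$ and $M$ are even, the number of $b\in\Lambda$ with $Q(b)=M$ is
\begin{equation}\label{eq:circle}
r(M)=\int_{-1/2}^{1/2}\Theta(s)e^{\pi Ms}\,dx,\qquad s=y+ix.
\end{equation}
We write $r(M)=I_0+I_1$, where $I_0$ is the integral over $|x|\le y$, and estimate the two parts in turn.

\subsection{The central arc}

\begin{lemma}\label{lem:major}
For $d$ larger than an absolute constant, $I_0\ge\dfrac{B}{2\sqrt{\Delta d}}$.
\end{lemma}

\begin{proof}
By Poisson summation,
\[
I_0=\Delta^{-1/2}\sum_{w\in\Lambda^*}\int_{-y}^{y}f_w(x)\,dx,\qquad f_w(x)=s^{-d/2}\exp\Big(\pi Ms-\frac{\pi|w|^2}{s}\Big).
\]
Each integral is real. Put
\[
\nu=\frac d2-1,\qquad W=\frac{\nu}{2\pi\sqrt M},\qquad\text{so that}\qquad \frac{\pi W^2}{y}=\frac{\nu^2}{2d}.
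\]

Consider first the vectors with $|w|>W$. For $|x|\le y$ we have $\operatorname{Re}(1/s)\ge1/(2y)$, and so
\[
\sum_{|w|>W}\int_{-y}^y|f_w|\,dx\le2B\sum_{|w|>W}e^{-\pi|w|^2/(2y)}\le2Be^{-\nu^2/(8d)}\,\theta_{\Lambda^*}\Big(\frac1{4y}\Big).
\]
Here $\nu^2/(8d)\ge d/32-1/8$ and $1/(4y)\ge Y$. By \eqref{eq:dual} and Lemma \ref{lem:theta}, this is $O(B\Delta e^{-0.03d})$.

For the vectors with $|w|\le W$ we extend the integral to the whole line. Since $\pi YW^2\le Yyd/8\le d/1000$, the number of these vectors is at most
\[
e^{\pi YW^2}\theta_{\Lambda^*}(Y)\le2\Delta e^{d/500}.
\]
For each of them,
\[
\int_{|x|>y}|f_w|\,dx\le B\int_{|u|>1}(1+u^2)^{-d/4}\,du=O(2^{-d/4}B).
\]
The total error made in extending the integrals is therefore also $O(B\Delta e^{-0.03d})$.

The extended integrals are classical. Expanding $e^{-\pi|w|^2/s}$ in a power series and inverting the Laplace transform term by term, we find
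\[
\int_{-\infty}^\infty f_0\,dx=\frac{2\pi(\pi M)^\nu}{\Gamma(d/2)},\qquad
\int_{-\infty}^\infty f_w\,dx=2\pi\Big(\frac{\sqrt M}{|w|}\Big)^{\nu}J_\nu\big(2\pi\sqrt M\,|w|\big)\quad(w\ne0).
\]
The Bessel function $J_\nu$ is positive on $(0,\nu]$ \cite[\S15.3]{Wa}. By the choice of $W$, the second integral is thus positive whenever $0<|w|\le W$, and we discard these terms. Since $\pi M=d/(2y)$, Stirling's formula shows that the first integral is $(2\sqrt\pi+o(1))B/\sqrt d$ as $d\to\infty$, where the $o(1)$ depends only on $d$. Altogether,
\[
I_0\ge\Delta^{-1/2}B\,\big(d^{-1/2}-O(\Delta e^{-0.03d})\big),
\]
and the lemma follows from \eqref{eq:det}.
\end{proof}

\subsection{The remaining arcs}

The next bound is Weyl's differencing argument for theta series, arranged so that the modular group acts; compare \cite{Go}.

\begin{lemma}\label{lem:weyl}
Let $y'\ge\sqrt3/2$ be the imaginary part of a point equivalent to $x+iy$ in the standard fundamental domain for $\SL_2(\ZZ)$. Then
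\[
|\Theta(y+ix)|\le\Delta^{1/2}\,(y'/y)^{d/4}\,\theta_\Lambda(y'/2).
\]
\end{lemma}

\begin{proof}
Expand $|\Theta|^2$ as a sum over pairs $v,v'\in\Lambda$, and put $h=v-v'$ and $u=(v+v')/2$. This gives
\[
|\Theta(y+ix)|^2=\sum_{h\in\Lambda}e^{-\pi y|h|^2/2}\sum_{u\in\Lambda+h/2}e^{-2\pi y|u|^2}e^{-2\pi ix\ip uh}.
\]
By Poisson summation, the inner sum has absolute value at most
\[
\Delta^{-1/2}(2y)^{-d/2}\sum_{w\in\Lambda^*}e^{-\pi|w+xh|^2/(2y)}.
\]
Letting $h$ range over all of $\Lambda^*$, we obtain $|\Theta(y+ix)|^2\le\Delta^{-1/2}(2y)^{-d/2}S(x+iy)$, where
\[
S(\zeta)=\sum_{h,w\in\Lambda^*}\exp\Big(-\frac{\pi|w+\zeta h|^2}{2\operatorname{Im}\zeta}\Big)
\]
and the norm is extended to a Hermitian norm on the complexification of $V$. The function $S$ is invariant under $\zeta\mapsto\zeta+1$ and $\zeta\mapsto-1/\zeta$, since each of these permutes the terms. We may therefore evaluate it in the fundamental domain. Summing first over $w$, and using \eqref{eq:mono}, \eqref{eq:dual} and \eqref{eq:poisson}, we get
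\[
S(x+iy)\le\theta_{\Lambda^*}\Big(\frac{y'}2\Big)\,\theta_{\Lambda^*}\Big(\frac1{2y'}\Big)\le\Delta\,\theta_\Lambda(y'/2)\cdot\Delta^{1/2}(2y')^{d/2}\theta_\Lambda(2y').
\]
As $\theta_\Lambda(2y')\le\theta_\Lambda(y'/2)$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:minor}
For $d\ge15$, we have $I_1=O(\Delta^{1/2}\,2^{-d/5}B)$.
\end{lemma}

\begin{proof}
Let $y\le|x|\le1/2$. With $y'$ as in Lemma \ref{lem:weyl}, put $\kappa=\kappa(x)=yy'$. If $(c,k)$ is the bottom row of the matrix which carries $x+iy$ to the fundamental domain, then
\[
\kappa=\frac{1}{c^2+(cx+k)^2/y^2}.
\]
Since $y'>y$, we may take $c\ge1$. If $c\ge2$, then $\kappa\le1/4$. If $c=1$, then $|x+k|\ge|x|\ge y$. In either case $\kappa\le1/2$.

We claim that $\theta_\Lambda(y'/2)\le2\kappa^{-d/20}$. If $y'\ge2Y$, Lemma \ref{lem:theta} gives $\theta_\Lambda(y'/2)\le2e^{d/1000}\le2\cdot2^{d/20}$, which suffices. If $y'<2Y$, then $\kappa<2Yy\le2^{-240}$, while
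\[
\theta_\Lambda(y'/2)\le\theta_\Lambda(1/4)\le2^d\theta_\Lambda(1)\le2^{12d}.
\]
This proves the claim. Lemma \ref{lem:weyl} now yields
\[
|\Theta(y+ix)|\le2\Delta^{1/2}y^{-d/2}\kappa^{d/5}\le16\,\Delta^{1/2}y^{-d/2}\,2^{-d/5}\kappa^3.
\]
Finally,
\[
\int_{y\le|x|\le1/2}\kappa^3\,dx\le\sum_{c\ge1}\sum_{k\in\ZZ}\int_{-1/2}^{1/2}\frac{dx}{(c^2+(cx+k)^2/y^2)^3}
=y\sum_{c\ge1}\frac1{c^5}\int_{-\infty}^\infty\frac{du}{(1+u^2)^3}=O(y).
\]
Multiplying by $|e^{\pi Ms}|=e^{d/2}$ gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rep}]
By \eqref{eq:circle} and Lemmas \ref{lem:major} and \ref{lem:minor},
\[
r(M)\ge\Delta^{-1/2}B\,\Big(\frac1{2\sqrt d}-O(\Delta\,2^{-d/5})\Big).
\]
In view of \eqref{eq:det}, this is positive once $d$ exceeds an absolute constant.
\end{proof}

\section{Short null vectors}\label{sec:null}

\subsection{Hermite's inequality on the light cone}

We can now combine the two preceding sections.

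\begin{theorem}\label{thm:null}
There is an absolute constant $C_0\ge1$ with the following property. For every unimodular Lorentzian lattice $L\subset V$ of rank $d$, and every $\tau\in V$ with $Q(\tau)=-1$, there is a null vector $z\in L$ with
\[
|\ip z\tau|\le C_0\sqrt d .
\]
\end{theorem}

\begin{proof}
If $L$ is not admissible for the majorant of $\tau$, it has a null vector with $2\ip z\tau^2=|z|^2\le4d$, and we are done. So assume that $L$ is admissible.

Suppose first that $d$ is large enough that $d-1\ge d_0$ and $625d\le e^{(d-1)/200}$. Proposition \ref{prop:cover} gives a vector $a\in L$ with $|a-20\sqrt d\,\tau|\le5\sqrt d$. Then
\[
|a_+|\le5\sqrt d,\qquad 15\sqrt d\le|\ip a\tau|\le25\sqrt d,
\]
and so the integer $m=-Q(a)$ satisfies $200d\le m\le625d$.

The lattice $\Lambda=L\cap a^\perp$ is positive definite and integral, of rank $d-1$. Since $L$ is unimodular, the determinant of $\Lambda$ is $|Q(a_0)|$, where $a_0$ is a primitive vector of $L$ proportional to $a$. In particular it is at most $m$, and Theorem \ref{thm:rep} applies to $\Lambda$. Let $j$ be the least even positive integer with $200j^2\ge A$. Then $j^2m$ is even and at least $Ad$, so there is a vector $b\in\Lambda$ with $Q(b)=j^2m$.

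The two lattice vectors $z_\pm=ja\pm b$ satisfy
\[
Q(z_\pm)=-j^2m+j^2m=0,\qquad \ip{z_\pm}{a}=-jm<0 .
\]
They are therefore null vectors in the same half of the light cone, and so $\ip{z_+}\tau$ and $\ip{z_-}\tau$ have the same sign. Their sum is $2j\ip a\tau$. Hence one of them has absolute value at most $j|\ip a\tau|\le25j\sqrt d$, as required.

Finitely many values of $d$ remain, and for these it is enough to give a bound depending only on $d$. Every nonzero vector of $L$ has length at least $1$, by admissibility if it is null and by integrality otherwise. Since $L$ has covolume $1$, a reduced basis consists of vectors whose lengths are bounded in terms of $d$. The Gram matrix of $\ip{\cdot}{\cdot}$ in this basis then belongs to a finite set depending only on $d$. Every indefinite unimodular form has a nontrivial integral zero \cite[Chapter V, Theorem 3]{Se}. Fixing one zero for each matrix in the finite set gives a null vector of bounded length.
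\end{proof}

\subsection{Comparison with descent by reflections}

It may help to see where the earlier bounds lose their factor. The classical argument \cite{Ca,BD} starts from a primitive null vector $z\in L$ and reflects it in another lattice vector $v$. After clearing denominators, the result is
\[
z'=Q(v)z-2\ip vz\,v .
\]
This depends only on $v$ modulo $\RR z$, so $|z'|\le3|\bar v|^2|z|$, where $\bar v$ is the Euclidean projection of $v$ away from $z$. The projected lattice has covolume $1/|z|$. One can thus arrange $|\bar v|^2\le\gamma_{d-1}|z|^{-2/(d-1)}$, where Hermite's constant $\gamma_{d-1}$ has order $d$. The descent is guaranteed to make progress only while $|z|>(3\gamma_{d-1})^{(d-1)/2}$. It needs a vector $\bar v$ of length less than one, whereas the proof above uses only vectors of length of order $\sqrt d$.

\section{The approximation constants of the sphere}\label{sec:sphere}

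\subsection{Dirichlet's theorem}

The upper bound in \eqref{eq:main} is a translation of Theorem \ref{thm:null}.

\begin{theorem}\label{thm:upper}
There is an absolute constant $C$ such that, for all $n\ge1$, $\alpha\in S^n$ and $N\ge1$, some rational point $p/q\in S^n$ satisfies
\[
q\le N,\qquad\Big\|\alpha-\frac pq\Big\|\le\frac{C\sqrt n}{\sqrt{qN}} .
\]
\end{theorem}

\begin{proof}
Put $H=C_0\sqrt{n+2}$. We prove the bound $3H/\sqrt{qN}$, which gives the theorem with $C=6C_0$. If $N<2H$, any point with $q=1$ will do, since $2\le3H/\sqrt N$.

If $N\ge2H$, define $t$ by $e^t=N/H$, so that $\sinh t\ge3e^t/8$. Theorem \ref{thm:null}, applied to $\ZZ^{n+2}$ and $\tau_t$, gives a null vector $z=(p,q)$ with $|\ip z{\tau_t}|\le H$. We may take $q>0$. Both terms on the right of \eqref{eq:height} are then at most $H$, so that
\[
q\le He^t=N,\qquad q\,\Big\|\alpha-\frac pq\Big\|^2\le\frac{2H}{\sinh t}\le\frac{16H^2}{3N}.\qedhere
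\]
\end{proof}

\subsection{A badly approximable point}

For the lower bound we use the familiar construction by nested caps. It is usually driven by a simplex lemma, which restricts the rational points of small height in a small ball; see \cite{KS} for quadrics. Using Lemma \ref{lem:few} in its place allows denominators larger by a factor of order $\sqrt n$.

\begin{theorem}\label{thm:lower}
For every $n\ge1$ there is a point $\alpha\in S^n\setminus\QQ^{n+1}$ such that
\[
\Big\|\alpha-\frac pq\Big\|\ge\frac{10^{-5}\sqrt n}{q}
\]
for all $p/q\in S^n$ with $q>\sqrt n$.
\end{theorem}

\begin{proof}
For $j\ge0$, let $\rho_j=300^{-j}$, and let $R_j$ be the set of points of $S^n$ which can be written $p/q$ with $q\le\sqrt n/\rho_j$.

We first show that a closed ball of radius $\rho_j$ contains at most $64^n$ points of $R_j$. Choose a null vector $z=(p,q)$ with $q\le\sqrt n/\rho_j$ for each such point. For two different points, \eqref{eq:pair} shows that $Q(z-z')$ is a positive even integer, at most $(n/\rho_j^2)(2\rho_j)^2=4n$. Lemma \ref{lem:few}, with $d=n+2$ and $k=2n$, bounds the number of points by $\binom{3n+3}{2n}\le2^{3n+3}\le64^n$.

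Starting from any $\alpha_0\in S^n$, we now choose points $\alpha_j\in S^n$ such that
\begin{equation}\label{eq:nested}
\|\alpha_{j+1}-\alpha_j\|\le\rho_j/2,\qquad\operatorname{dist}(\alpha_{j+1},R_j)>2\rho_{j+1}.
\end{equation}
Suppose that $\alpha_j$ has been chosen and that no such $\alpha_{j+1}$ exists. Then the cap $\{\beta\in S^n:\|\beta-\alpha_j\|\le\rho_j/2\}$ is covered by balls of radius $2\rho_{j+1}=\rho_j/150$ centered at points of $R_j$. Only centers within $\rho_j$ of $\alpha_j$ are relevant, and there are at most $64^n$ of them. Project orthogonally to the tangent space at $\alpha_j$. The cap maps onto an $n$-dimensional ball of radius
\[
\frac{\rho_j}2\sqrt{1-\rho_j^2/16}\ \ge\ 0.48\rho_j=72\cdot\frac{\rho_j}{150}.
\]
Comparing volumes gives $72^n\le64^n$, a contradiction. So the construction continues.

The points $\alpha_j$ converge to some $\alpha\in S^n$, and $\|\alpha-\alpha_{j+1}\|<\rho_{j+1}$. By \eqref{eq:nested}, we have $\operatorname{dist}(\alpha,R_j)>\rho_{j+1}$ for every $j$. In particular $\alpha$ is not rational. Given $p/q\in S^n$ with $q>\sqrt n$, take $j\ge1$ with $\sqrt n/\rho_{j-1}<q\le\sqrt n/\rho_j$. Then
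\[
\Big\|\alpha-\frac pq\Big\|>\rho_{j+1}=\frac{\rho_{j-1}}{90000}>\frac{\sqrt n}{90000\,q}.\qedhere
\]
\end{proof}

Together, Theorems \ref{thm:upper} and \ref{thm:lower} prove \eqref{eq:main}.

\subsection{Horoballs}

We close with the hyperbolic form of these results. To each primitive null vector $z=(p,q)\in\ZZ^{n+2}$ with $q>0$, attach the horoball
\[
\mathcal B_z=\{\tau\in H^{n+1}:|\ip z\tau|\le1/\sqrt2\}.
\]
For distinct $z,z'$ we have $1\le|\ip z{z'}|\le2|\ip z\tau||\ip{z'}\tau|$, so these horoballs have disjoint interiors. They are the analogues of the Ford circles. Let $\mathcal B$ be their union.

\begin{cor}
Every point of $H^{n+1}$ lies within distance $\frac12\log n+O(1)$ of $\mathcal B$. There is a geodesic ray which stays at distance at least $\frac12\log n-O(1)$ from $\mathcal B$.
\end{cor}

\begin{proof}
The distance to $\mathcal B_z$ from a point $\tau$ outside it is $\log(\sqrt2\,|\ip z\tau|)$, so the first statement follows from Theorem \ref{thm:null}. For the second, take $\alpha$ as in Theorem \ref{thm:lower}. By \eqref{eq:height} and the inequality of the arithmetic and geometric means,
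\[
|\ip z{\tau_t}|\ge q\,\Big\|\alpha-\frac pq\Big\|\sqrt{1-e^{-2t}},
\]
and the right side is at least $\frac12\cdot10^{-5}\sqrt n$ when $q>\sqrt n$ and $t\ge1$. For the finitely many $z$ with $q\le\sqrt n$, we have $|\ip z{\tau_t}|\to\infty$ as $t\to\infty$, since $\alpha$ is irrational. The ray $\tau_t$, started at a large enough $t$, has the required property.
\end{proof}

In particular, the order $\sqrt d$ in Theorem \ref{thm:null} cannot be improved.

\end{document}
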